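\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assume}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\VV}{\mathbb V}\newcommand{\TT}{\mathbb T}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}\newcommand{\cP}{\mathcal P}
\newcommand{\uu}{\mathbf u}\newcommand{\vv}{\mathbf v}\newcommand{\yy}{\mathbf y}
\newcommand{\fg}{\mathfrak g}\newcommand{\fe}{\mathfrak e}
\newcommand{\fa}{\mathfrak a}\newcommand{\fm}{\mathfrak m}
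\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Orb}{Orb}\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Alb}{Alb}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\As}{As}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\FJ}{FJ}
\DeclareMathOperator{\NT}{NT}

\title[Heights of Fourier--Jacobi cycles]{A Gross--Zagier formula for Fourier--Jacobi cycles, up to logarithms of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Yifeng Liu introduced the semi-Lie arithmetic fundamental lemma as a step toward a formula relating heights of Fourier--Jacobi cycles for $\U(n)\times\U(n)$ to the derivative $L'(\frac12,\Pi_1\times\Pi_2\otimes\mu)$. We prove such a formula for every $n\ge3$, up to a linear form in the logarithms of finitely many primes. The base is any totally real field other than $\Q$. The ramification is arbitrary, provided each $\Pi_i$ is supercuspidal at some split place. The main local ingredient is an archimedean semi-Lie arithmetic fundamental lemma, which we prove in every rank.
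\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Throughout, $F\neq\Q$ is a totally real field, $E/F$ is a CM extension, $n\ge3$, and $d=n-1$.

\subsection{Brief history and motivation}
\subsubsection{The purpose of the semi-Lie AFL}
Liu \cite{Liu} constructed Fourier--Jacobi cycles on $X\times X\times A_\mu$, where $X$ is a unitary Shimura variety of dimension $d$ and $A_\mu$ is a CM factor of its Albanese variety. His arithmetic Gan--Gross--Prasad conjecture \cite[Conjecture 1.5]{Liu} expresses their heights through the central derivative of a Rankin--Selberg $L$-function. The semi-Lie arithmetic fundamental lemma (AFL) is the identity this requires at an unramified inert place. It is now a theorem \cite{Z,MZ,ZZ}. Following \cite{LRZ}, Chen \cite{Chen} conjectured an extension to the spherical Hecke algebra and proved it for $n=2$. Here we take up the global formula that motivates these local identities.

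\subsubsection{Earlier work}
The formula for the central \emph{value} was proved by Boisseau, Lu and Xue \cite{BLX2,BLX3}, after work of Liu and Xue. For the derivative, the case $n=2$ is a form of the triple product problem studied in \cite{YZZ}. In the Bessel case there is a formula for $p$-adic heights \cite{DZ}, in which no archimedean term occurs. We know of no earlier result relating complex heights of Fourier--Jacobi cycles to $L$-functions of cuspidal representations for $n\ge3$.

One obstacle lies at the real places. The partial Gaussians of \cite{Z} treat one characteristic polynomial at a time, and do not isolate a representation. Mihatsch, Sankaran and Yang \cite{MSY} built genuine Gaussian test functions from Kudla--Millson forms. Qiu \cite{Qiu} recently compared the derivatives of their orbital integrals with periods of Green currents, for the ball of dimension two.

\subsection{Formulation of the height formula}
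We fix the following data.
\begin{itemize}
\item On the analytic side, $\Pi_1$ and $\Pi_2$ are conjugate self-dual cuspidal representations of $\GL_n(\A_E)$. Their archimedean components are the base change of the trivial representation of the compact group $\U(n)$. The character $\mu$ of $\A_E^\times/E^\times$ is conjugate symplectic of weight one. We assume $\varepsilon(\frac12,\Pi_1\times\Pi_2\otimes\mu)=-1$.
\item On the geometric side, let $\omega$ be the Weil representation of \S\ref{sec:back}. The local Gan--Gross--Prasad theorem \cite{GI} supplies a totally definite incoherent hermitian space $\VV$ of rank $n$, and representations $\pi_i$ of $G=\U(\VV)$ with base change $\Pi_i$, such that $\pi_1\otimes\pi_2\otimes\omega$ has an invariant functional. Put $\pi=\pi_1\boxtimes\pi_2$, and let $X$ be the Shimura variety of $\VV$.
\item The two sides are linked by a test function $f=f_1\otimes f_2\otimes\phi_1\otimes\phi_2$. It has local relative characters $J_{\pi_v}(f_v)$. It also defines two Hecke correspondences and a line bundle on $X\times X$. Their arithmetic triple product $h(f)$ (Definition \ref{def:h}) is a Beilinson--Bloch--Poincar\'e height of Fourier--Jacobi cycles (Lemma \ref{lem:height}).
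\end{itemize}

\begin{assume}\label{ass}
For $i=1,2$ there is a place $w_i$ of $F$, split in $E$, at which $\Pi_i$ is supercuspidal. We allow $w_1=w_2$.
\end{assume}

For a finite set $S$ of rational primes put $\cL_S=\sum_{p\in S}\Qb\log p$. We work on a smooth model over the $S$-integers. So $h(f)$ is defined unconditionally, as an element of $\C/\Omega\cL_S$. Here $\Omega$ is a CM period, defined in \S\ref{sec:back}, which accounts for our normalization of Albanese maps by theta series.

\subsection{Results}
\begin{theorem}[Height formula for Fourier--Jacobi cycles]\label{thm:main}
Suppose Assumption \ref{ass} holds. Let $S_0$ be a finite set of primes containing $2$ and all primes at which the data ramify. Let $f_{S_0}$ be any algebraic cuspidal test function at the places above $S_0$.

There are a finite set of primes $S_1$, which can be taken disjoint from $S_0$ and from any prescribed finite set, and an algebraic test function $f_{S_1}$ with nonzero relative character, with the following property. Put $S=S_0\cup S_1$, and let $f$ be $f_{S_0}\otimes f_{S_1}$ at $S$ and standard elsewhere. Then
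\[
h(f)\equiv c\,\frac{(L^S)'(\frac12,\Pi_1\times\Pi_2\otimes\mu)}{L^S(1,\Pi_1,\As^{(-1)^n})\,L^S(1,\Pi_2,\As^{(-1)^n})}\prod_{v\mid S\infty}\frac{J_{\pi_v}(f_v)}{\kappa(\pi_v)}\pmod{\Omega\cL_S}.
\]
Here $L^S$ omits the places above $S$ and $\infty$, and the product is extended linearly. The $\kappa(\pi_v)$ are the explicit constants of \cite{BLX2}. The constant $c\ne0$ depends only on $n$, $E/F$ and the Haar measures.
\end{theorem}

Our second result is local. Its precise forms are Theorem \ref{thm:lie} and Proposition \ref{prop:gauss}.

\begin{theorem}[Archimedean semi-Lie AFL]\label{thm:intro-arch}
In every rank, the derivative of the weighted orbital integral of the Kudla--Millson Gaussian is minus the integral of a Green current on orbits of signature $(n-1,1)$. It vanishes on orbits of signature $(n-k,k)$ with $k\ge2$.
\end{theorem}

\begin{remark}[What is not proved]
Theorem \ref{thm:main} falls short of Liu's conjecture. We do not show that the coefficients of the logarithms vanish, we need Assumption \ref{ass}, and we do not compare $c$ with his normalization. In particular, we do not deduce that a nonzero derivative forces a nonzero cycle.
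\end{remark}

The proof has three steps.
\begin{itemize}
\item The number $h(f)$ is the height of a derived CM cycle plus an archimedean integral. The first term is computed by the semi-Lie AFL at all good inert places and by modularity, following \cite{Z,MZ}.
\item Theorem \ref{thm:intro-arch} converts the total into a convergent spectral sum. This sum contains the desired derivative, but also infinitely many non-cohomological terms.
\item Applying the Casimir operator to the archimedean identity shows that those terms cancel. A Hecke operator then isolates $\Pi_1\boxtimes\Pi_2$.
\end{itemize}

\subsection{Roadmap}
Sections \ref{sec:back} and \ref{sec:orb} set up test functions and weighted orbital integrals. Section \ref{sec:arch} evaluates the archimedean derivative. Section \ref{sec:geo} defines the geometric side, and Section \ref{sec:int} computes its intersection numbers. Section \ref{sec:proof} proves Theorem \ref{thm:main}.

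\section{General background}\label{sec:back}
\subsection{Notation}
\begin{itemize}
\item $\eta$ is the quadratic character of $E/F$, also applied to determinants. We fix $\Qb\subset\C$ and the standard additive character of $\A_F/F$.
\item Fix $\delta\in E^\times$ with $\bar\delta=-\delta$. For a hermitian space $V$, let $\omega$ be the Weil representation of $\U(V)$ attached to $\delta(\ ,\ )$ and $\mu$. Since $\mu$ has weight one, we can choose the signs of $\delta$ so that at every real place the vacuum vector is $\U(V)$-fixed when $V$ is positive definite. Our $\mu$ is the $\bar\mu$ of \cite{BLX3}.
\item The Weyl transform $\ddagger\colon\omega\otimes\omega^\vee\to\cS(V)$ satisfies
\[\theta(x,\phi_1)\theta^\vee(x,\phi_2)=\sum_{u\in V}(\phi_1\otimes\phi_2)^\ddagger(x^{-1}u).\]
At a definite real place $v$ it takes the pair of vacuum vectors to $e^{-2\pi y_v(u,u)}$. The point $\tau_0=(iy_v)_v$ is a CM point for $E$.
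\item $\Omega$ is a nonzero value at $\tau_0$ of a Hilbert modular form of parallel weight $n$ with algebraic Fourier coefficients. By \cite{Shi}, such forms span all forms of weight $n$, and their values at $\tau_0$ lie in $\Omega\Qb$.
\item At finite places, Haar measures give algebraic volumes to compact open subgroups, and volume one to the standard ones outside $S_0$. Compact real unitary groups have volume one.
\end{itemize}

\subsection{Test functions}
A \emph{test function} at $v$ is an element of $\cS(G_v)\otimes\cS(G_v)\otimes\omega_v\otimes\omega_v^\vee$, completed at real places. Its relative character is
\[J_{\pi_v}(f)=\int_{G_v}\tr\bigl(\pi_1(h)\pi_1(f_1)\bigr)\tr\bigl(\pi_2(h)\pi_2(f_2)\bigr)\langle\omega(h)\phi_1,\phi_2\rangle\,dh.\]
This distribution is nonzero \cite[Theorem 1.3]{BLX3}, since $\pi_v$ is tempered \cite{Car}.

The \emph{standard} test function is the unramified one at a finite place. At a real place it consists of the constant functions and the vacuum vectors. A test function is \emph{algebraic} if its finite part is $\Qb$-valued. It is \emph{cuspidal} if $f_{i,w_i}$ lies in the Bernstein component of $\pi_{i,w_i}$, for $i=1,2$.

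\subsection{Base change}\label{sec:bc}
We use the following consequence of \cite{Mok,KMSW}. An automorphic representation $\sigma$ of an anisotropic $\U(V)$ which is supercuspidal at a split place has a cuspidal base change, compatible at all places. By \cite{Ram}, the base change is determined by the Hecke eigenvalues at almost all split places. These eigenvalues therefore determine the infinitesimal character of $\sigma$. If that character is the one of the trivial representation, the eigenvalues are algebraic and $\sigma_\infty$ is a discrete series \cite{Clo}.

\section{Matching and weighted orbital integrals}\label{sec:orb}
\subsection{Definitions}
We work at one place and omit it from the notation. Put $S_n=\{\gamma\in\GL_n(E):\gamma\bar\gamma=1\}$ and $V'=F^n\times(F^n)^\vee$. Let $\GL_n(F)$ act on $\yy=(\gamma,\uu,\vv)\in S_n\times V'$ by $a^{-1}\yy=(a^{-1}\gamma a,a^{-1}\uu,\vv a)$. The letter $\alpha$ always denotes a characteristic polynomial.

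\begin{definition}[Regular elements and matching]
We call $\yy$ \emph{regular} if $\alpha(\gamma)$ is squarefree and $\det(\vv\gamma^{i+j}\uu)_{0\le i,j<n}\neq0$. We call $(g,u)\in\U(V)\times V$ \emph{regular} if $\alpha(g)$ is squarefree and $u$ is cyclic for $g$. They \emph{match} if $\alpha(\gamma)=\alpha(g)$ and $\vv\gamma^i\uu=(g^iu,u)$ for all $i$.
\end{definition}

Each regular orbit in $S_n\times V'$ matches exactly one orbit, for exactly one $V$. On the unitary side set
\[f_\natural(g,u)=\int f_1(a)f_2(ga)\bigl(\phi_1\otimes\omega^\vee(a)\phi_2\bigr)^\ddagger(u)\,da,\]
and let $\Orb((g,u),f)$ be the $\U(V)$-orbital integral of $f_\natural$.

On the linear side a test function is $f'=f_1'\otimes f_2'\otimes\phi'\in\cS(\GL_n(E)^2\times E^n)$. Put $R_s(h)\phi'(z)=\mu(\det h)|\det h|_E^{1/2+s}\phi'(zh)$. Let $\dagger\colon\cS(E^n)\to\cS(V')$ be the partial Fourier transform of \cite{BLX2}, in coordinates for which matching has the form above. Let $e=0$ for odd $n$ and $e=1$ for even $n$. For $\gamma=x\bar x^{-1}$ set
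\begin{align*}
f'_{\natural,s}(\yy)&=\int_{\GL_n(E)}\int_{\GL_n(F)}f_1'(h^{-1})f_2'(h^{-1}xa)\mu(\det xa)^e(R_s(h)\phi')^\dagger(\uu,\vv)\,da\,dh,\\
\Orb(\yy,f',s)&=\epsilon(\yy)\int_{\GL_n(F)}f'_{\natural,s}(a^{-1}\yy)\,\eta(a)|\det a|_E^s\,da.
\end{align*}
The transfer factor is $\epsilon(\yy)=\mu(\det\gamma)^{-\lfloor n/2\rfloor}\mu(\det(\uu,\gamma\uu,\dots,\gamma^{n-1}\uu))$. We write $\partial$ for the derivative at $s=0$. By Dixmier--Malliavin, every Schwartz function has the form $f_\natural$, respectively $f'_{\natural,0}$.

We say $f'$ \emph{matches} a collection $(f^V)_V$ if their orbital integrals at $s=0$ agree on matching orbits. Matching a single $f$ means that the other members are zero.

\subsection{Results that we quote}
\begin{itemize}
\item[(F1)] At finite places matching functions exist in both directions, and the standard functions match outside $S_0$ \cite{BLX2}. Applying a $\Qb$-linear projection $\C\to\Qb$ shows that algebraic functions have algebraic matches.
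\item[(F2)] Let $I_\Pi$ be the local relative character built from the Rankin--Selberg and Flicker--Rallis functionals. At every place and in every rank, $f'$ matches $(f^V)$ if and only if $J_\sigma(f^V)=\kappa(\sigma)I_{\mathrm{BC}(\sigma)}(f')$ for all $V$ and all tempered $\sigma$ with a Fourier--Jacobi model \cite[\S1.2 and Part II]{BLX2}. We adapt the nonzero constants $\kappa(\sigma)$ to our measures and transfer factor.
\item[(F3)] Since $L(\frac12,\Pi_1\times\Pi_2\otimes\mu)=0$, the Fourier--Jacobi period vanishes on every cuspidal representation of any $\U(V)^2$ with weak base change $\Pi_1\boxtimes\Pi_2$ \cite[Theorem 1.1]{BLX3}.
\item[(F4)] At an inert place outside $S_0$, let $f'$ be standard and let $\yy$ match $(g,u)$ in the nonsplit space. Then $-\partial\Orb(\yy,f')=2\Int(g,u)\log q_v$. Here $\Int(g,u)$ is the intersection number, on the Rapoport--Zink space, of the derived fixed locus of $g$ and the divisor of $u$. This is \cite[Conjecture 1.12]{Liu}, proved in \cite{Z,MZ,ZZ}.
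\end{itemize}

\subsection{Exchanging the two factors}
Put $\iota f=f_2\otimes f_1\otimes\phi_1\otimes\phi_2$ and $\iota f'=\eta(-1)^{n(n-1)/2}f_2'\otimes f_1'\otimes\phi'$. At a real place $v$, call $\alpha$ \emph{compact} if its roots have absolute value one. Let $O(\uu,\vv,s)$ be the rank one weighted orbital integral of the partial Gaussian $(\uu+\vv)e^{-\pi y_v(\uu^2+\vv^2)}$ of \cite{Z}, scaled so that $O(\uu,\vv,0)=\mathbf 1_{\uu\vv>0}\,e^{-2\pi y_v\uu\vv}$.

\begin{lemma}[Exchange]\label{lem:swap}
\textup{(a)} If $f'$ matches $f$, then $\iota f'$ matches $\iota f$.

\textup{(b)} Let $v$ be real, and let $\mathcal A$ be a finite set of compact squarefree polynomials. There is a test function $f_v''$, supported over compact squarefree polynomials, such that
\[\Orb((\gamma,\uu,\vv),f_v'',s)=\prod_iO(\uu_i,\vv_i,s)=\Orb((\gamma^{-1},\uu,\vv),\iota f_v'',s)\]
for all $s$ and all diagonal $\gamma$ with $\alpha(\gamma)\in\mathcal A$.
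\end{lemma}
\begin{proof}
Fix $\alpha$. Let $M=E[\gamma]$, let $M_0$ be its subalgebra fixed by conjugation, and write $\gamma=x\bar x^{-1}$ with $x\in M^\times$. Put $\tilde f_i(b)=\int f_i'(ba)\eta(a)^{n+1}da$. Changes of variables give
\begin{align*}
\Orb((g,u),f)&=\iint f_1(b^{-1}b')f_2(b^{-1}gb')\bigl(\omega(b)\phi_1\otimes\omega^\vee(b')\phi_2\bigr)^\ddagger(u)\,db\,db',\\
\Orb(\yy,f',s)&=\epsilon(\yy)\mu(\det x)^e\int\tilde f_1(h^{-1})\tilde f_2(h^{-1}x)(R_s(h)\phi')^\dagger(\uu,\vv)\,dh.
\end{align*}
The weights are left invariant under the norm one torus $M^1$ and under $M_0^\times$, respectively. Insert cutoff functions for these tori. The two expressions become rank one orbital integrals, for $M/M_0$ and $\mu\circ\mathrm{Nm}_{M/E}$, of vectors $Y\in\omega\otimes\omega^\vee$ and $Y_s'\in\cS(E^n)$.

Now exchange the factors and invert $g$ and $x$. The substitutions $b'\mapsto gb'$ and $h\mapsto x^{-1}h$ replace $Y$ by $(1\otimes\omega^\vee(g))Y$ and $Y_s'$ by $R_s(x^{-1})Y'_s$. The factor $\epsilon(\yy)\mu(\det x)^e$ changes by exactly the sign built into $\iota$. In rank one, the two operations multiply the relative characters by the same number, the value of the character at $g=x/\bar x$. So they preserve matching, by (F2). This proves (a).

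For (b), let $\phi_0\in\cS(\C)$ be whichever of $ze^{-|z|^2}$ and $\bar ze^{-|z|^2}$ is fixed by $R_s(\U(1))$. Up to the action of $\R^\times$ and a scalar, $\phi_0^\dagger=(\uu\pm\vv)e^{-\pi y'(\uu^2+\vv^2)}$. This matches $e^{-2\pi y'|(u,u)|}$ on one of the two hermitian lines. By the previous paragraph that function is fixed by $1\otimes\omega^\vee(\U(1))$, so it comes from the vacuum vectors on the positive line. Thus we may normalize $\phi_0$ so that $\phi_0^\dagger$ is the partial Gaussian.

For unitary diagonal $x$ near a regular point, $(h,x)\mapsto(h^{-1},h^{-1}x)$ identifies $M_0^\times\backslash\GL_n(\C)\times\{x\}$ with an open subset of $(\GL_n(\C)/\GL_n(\R))^2$. Let $h$ run over a small local section on which $|\det h|=1$. Choose $f''_v$ so that its average over $\GL_n(\R)^2$ is a bump function in $(h,x)$ times $R_0(h)^{-1}\phi_0^{\otimes n}$. After scaling, this gives the first equality for one $\alpha$, and we add over $\mathcal A$. The second equality follows because $R_s(x^{-1})$ fixes $\phi_0^{\otimes n}$.
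\end{proof}

\subsection{Test functions with regular support}
The first half of the next proof adapts an idea of Ichino and Zhang \cite{IZ}. Write $\psi^h(g)=\psi(h^{-1}gh)$.

\begin{lemma}[Auxiliary test functions]\label{lem:aux}
Let $w$ be split. There is an algebraic test function $f_w$ with $J_{\pi_w}(f_w)\ne0$ and
\[f_{w,\natural}=(\psi-\psi^h)\otimes\phi,\qquad h\in\SL_n(F_w),\]
where $\psi\otimes\phi$ and $\psi^h\otimes\phi$ are supported on regular pairs $(g,u)$ with $(u,u)\neq0$.
\end{lemma}
\begin{proof}
Omit $w$. Let $\ell$ be the invariant functional on $\pi_1\otimes\pi_2\otimes\omega$ with $\int_G\langle h\nu,\nu'\rangle dh=\ell(\nu)\overline{\ell(\nu')}$, and choose a pure tensor $\nu$ with $\ell(\nu)=1$. Let $\rho$ be the Heisenberg representation. Then, as an iterated integral,
\[J_\pi(f)=\int_{G^2}\int_{G\times V}f_\natural(g,u)\bigl\langle(1\otimes\pi_2(g)\otimes\rho(u))h_2\nu,h_1\nu\bigr\rangle.\]
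We claim that it converges absolutely. For a lattice $\Lambda\subset V$ put $N(h)=[\Lambda:\Lambda\cap h\Lambda]$. Fourier inversion gives
\[\int_\Lambda|\langle\rho(u)a,b\rangle|^2du=\vol(\Lambda)\int_{\Lambda^\vee}\langle\rho(u)a,a\rangle\overline{\langle\rho(u)b,b\rangle}\,du.\]
When $a$ and $b$ are translates of a fixed vector by $h_2$ and $h_1$, the right side is $O(N(h_1)^{-1/2}N(h_2)^{-1/2})$. The matrix coefficients of $\pi_i$ are bounded by Harish-Chandra's function $\Xi$, and the average of $\Xi(h_1^{-1}kh_2)$ over the maximal compact subgroup is $\Xi(h_1)\Xi(h_2)$. So the integral is bounded by a multiple of $(\int_G\Xi^2N^{-1/4})^2$. This is finite, since $N$ grows exponentially in every direction. Hence $J_\pi$ is integration of $f_\natural$ against a locally integrable function $j(g,u)$.

Suppose $j$ were invariant under $\SL_n$-conjugation of $g$ alone, or equivalently under $\SL_n$ acting on $u$ alone. Let $A(\phi)\colon\pi_2\to\pi_1^\vee$ be the map given by $\ell$. Then $A(\phi')^*A(\phi)$ would be $\SL_n$-invariant in $(\phi,\phi')$. Now $A$ factors through the quotient $\omega_\chi$ of $\omega$ by a unitary central character. This is a degenerate principal series, irreducible under $\SL_n$ as $n\geq3$. By Schur's lemma $A(\phi')^*A(\phi)$ would be a fixed scalar times $\langle\phi,\phi'\rangle_{\omega_\chi}$. So $\pi_2\otimes\omega_\chi$ would embed in $\pi_1^\vee$. This is false: by \cite{JPSS}, every irreducible generic representation with the right central character is a quotient of $\pi_2\otimes\omega_\chi$.

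Thus $j(g,u)\ne j(hgh^{-1},u)$ on a set of positive measure, for some $h$. The support conditions define an open set of full measure, so we can take $\psi$ and $\phi$ to be indicator functions of small sets. Finally take $f_1$ to be the idempotent of a small compact open subgroup, $f_2=\psi-\psi^h$, and the Weil component with Weyl transform $\phi$.
\end{proof}

\subsection{The global distribution}\label{sec:global}
Choose three split places $w,w',w''$ away from $S_0$. We choose algebraic matching functions at all finite places as follows.
\begin{itemize}
\item At $S_0$ use $f_{S_0}$. By (F2) we may take $f'_{i,w_i}$ in the supercuspidal component.
\item At $w$ use Lemma \ref{lem:aux}. Take $f'_{1,w}$ supported near $1$, so that $f'_{w,\natural,s}$ is independent of $s$ and has regular support.
\item At $w'$ use the image under $\iota$ of such a pair.
\item At $w''$ choose $f'$ first, with $I_{\Pi_{w''}}(f')\neq0$ and $\phi'(0)=\widehat{\phi'}(0)=0$. This is possible because the center, acting on $\phi'$, acts on $I_\Pi$ by a unitary character and on these two functionals by non-unitary ones.
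\item Elsewhere use standard functions.
\end{itemize}
With any Schwartz functions at the real places, define
\[I(f',s)=\int_{[\GL_{n,E}]}\int_{[\GL_{n,F}]^2}K_{f_1'}(h,a_1)K_{f_2'}(h,a_2)\,\eta(a_1a_2)^{n+1}\sum_{z\in E^n}(R_s(h)\phi')(z).\]
The kernels are cuspidal, and the choice at $w''$ makes the theta series decay rapidly along the center. So $I(f',s)$ is entire and invariant under $\iota$. It has two absolutely and locally uniformly convergent expansions
\begin{equation}\label{eq:rtf}
\sum_{\Pi'}I_{\Pi'}(f',s)=I(f',s)=\sum_{\yy\ \mathrm{regular}}\prod_v\Orb(\yy,f'_v,s).
\end{equation}
On the left, $\Pi'$ runs over pairs of conjugate self-dual cuspidal representations. The right side comes from unfolding $K_{f'_1}$ and applying Poisson summation, as in \cite{BLX2}. It converges because, for rational regular $\yy$, the height of $a$ is bounded by a power of the height of $a^{-1}\yy$. By symmetry \eqref{eq:rtf} also holds for $\iota f'$.

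For $\Pi=\Pi_1\boxtimes\Pi_2$, the Euler factorizations of the Rankin--Selberg, Flicker--Rallis and Petersson integrals (see \cite{BLX3}) give
\begin{equation}\label{eq:factor}
I_\Pi(f',s)=-c\,\frac{L^S(\frac12+s,\Pi_1\times\Pi_2\otimes\mu)}{\prod_iL^S(1,\Pi_i,\As^{(-1)^n})}\prod_{v\mid S\infty}I_{\Pi_v}(f_v',s).
\end{equation}
This defines $c$. The local factors are holomorphic at $s=0$ by temperedness.

\section{Evaluation of the archimedean weighted orbital integral}\label{sec:arch}
In this section the local extension is $\C/\R$.

\subsection{Kudla--Millson forms}
Let $(U,q)$ be a real quadratic space. Over the space of maximal negative subspaces, a vector $u=u_++u_-$ gives a section $u_-$ of the tautological bundle $U_-$. Let $\varphi(u)$ be the pullback of the Mathai--Quillen form, normalized to have the factor $e^{2\pi q(u_-)}$. It is closed, equivariant and multiplicative in orthogonal sums. As $t\to\infty$, the form $\varphi(tu)$ tends to the current of the zero locus $Z(u)$. Transgression gives a form $\psi(u)$ with Gaussian decay and $d\psi(u)=\varphi(u)-\delta_{Z(u)}$.

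The product $\varphi(u)e^{-\pi q(u)}$ is the Kudla--Millson form \cite{KM,Br}. So the coefficients of $\varphi(u)$ are $H(\sqrt{2\pi}u_+)e^{2\pi q(u_-)}$, with $H$ a Hermite polynomial of degree $\operatorname{rank}U_-$. If $\Box$ is the Laplacian of $q$, it follows that
\begin{equation}\label{eq:heat}
\partial_t\,\varphi(u/\sqrt t)=-\tfrac1{8\pi}\Box_u\bigl(\varphi(u/\sqrt t)\bigr).
\end{equation}
We use these forms in two settings. Regularity and matching are defined as before.

\subsubsection{The linear side}
Let $\yy=(x,\uu,\vv)\in\mathfrak{gl}_n(\R)\times V'$, with $q=\tr x^2+2\vv\uu$. Pull back to the cone $P$ of positive definite symmetric matrices $h$. The section becomes $h\mapsto(hx-x^\top h,\,h\uu-\vv^\top)$. Its linear part has determinant proportional to $\det(\uu,x\uu,\dots,x^{n-1}\uu)$, and we use it to orient $P$ and the zero loci.

For regular $\yy$ the section has a unique zero among symmetric matrices, whose signature is that of the matching hermitian space. Hence $\int_P\varphi(\yy)$ is $1$ if that space is positive definite, and $0$ otherwise. This is the Gaussian of \cite{MSY}. In the second case put
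\[A_n(\yy)=\int_P\varphi(\yy)\log\det h.\]

\subsubsection{The unitary side}
Let $V$ have signature $(n-1,1)$, and let $D$ be the ball of negative lines $L$. Let $x$ be self-adjoint and $u\in V$, with $q=\tr x^2+2(u,u)$. They give holomorphic sections of $\Hom(L,V/L)$ and $L^\vee$.

A transversal holomorphic section $\mathbf s$ of a hermitian bundle has a functorial Green current $\fg(\mathbf s)$, with $dd^c\fg(\mathbf s)+\delta_{Z(\mathbf s)}=\varphi(\mathbf s)$ \cite{BGS,GS}. It has Gaussian decay, and its wave front set is conormal to $Z(\mathbf s)$. In particular $\fg(u)$ is Kudla's function $\xi(u)=E_1(4\pi|(u_-,u_-)|)$. For regular $(x,u)$, the star product identity \cite[\S2.7]{GS} gives
\begin{equation}\label{eq:B}
B_n(x,u):=\int_D\fg(x,u)=\xi(u)(z_x)+\int_D\fg(x)\wedge\varphi(u).
\end{equation}
Here $z_x$ is the negative eigenline of $x$, and the term is omitted if there is none. Put $B_n=0$ in signature $(n-k,k)$ for $k\ge2$.

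A regular orbit is closed and free. So on both sides the norm of a regular element grows exponentially with the distance in the symmetric space. The resulting Gaussian decay justifies these integrals and our uses of Stokes' theorem. For $x$ alone the same holds modulo its centralizer.

\subsection{The identity on the Lie algebra}
The proof is an archimedean analogue of the induction by the Weil representation in \cite{BP,Z}.

\begin{theorem}[Archimedean semi-Lie AFL]\label{thm:lie}
In any rank $n\ge1$, let $\yy$ be regular and match $(x,u)$ in a space $V$ which is not positive definite. Then $A_n(\yy)=B_n(x,u)$.
\end{theorem}
\begin{proof}
For $n=1$ put $b=2|\uu\vv|^{1/2}$ and $h=|\vv/\uu|e^{2r}$. Then
\[A_1=4b\int_0^\infty r\sinh r\,e^{-\pi b^2\cosh^2r}dr=2\int_0^\infty\operatorname{erfc}(\sqrt\pi\,b\cosh r)\,dr=E_1(\pi b^2)=B_1.\]
Let $n\ge2$, and fix $x$ on both sides. Stokes' theorem gives
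\[A_n(\yy)=\int_{Z(x)}\varphi(\uu,\vv)\log\det h+\int_P\psi'(x)\wedge\varphi(\uu,\vv),\qquad\psi'(x)=-d\log\det h\wedge\psi(x).\]
The locus $Z(x)$ is empty unless $x$ has real eigenvalues. In that case it is $\R_{>0}^n$, and the integral over it is a sum of products of rank one integrals. So the first term is $\xi(u)(z_x)$ in signature $(n-1,1)$, and zero in the other signatures.

Call the second term $W'$, and view it as a function of $u\in V$ through matching. Let $W$ be the second term of \eqref{eq:B}, or zero in the other signatures. We must show that $w_t(u)=(W'-W)(u/\sqrt t)$ vanishes.

\emph{Step 1: an estimate.} Let $\beta$ be a Schwartz function on $V$ or $V'$, and let $t>0$ be bounded. Then
\begin{equation}\label{eq:est}
\int|\beta(u)|\,\|\varphi(u/\sqrt t)\|_z\,du\le C_\beta\,e^{-\varepsilon\operatorname{dist}(z,z_0)}.
\end{equation}
Indeed, by the Cartan decomposition there are coordinates in which $u_-$ has entries $(e^{r_j}u_j'-e^{-r_j}u_j'')/\sqrt2$ with $r_j\ge0$. In them $|u_+|\ll|u_-|+|u|$. With $k=\operatorname{rank}U_-$, the form is bounded by $t^{-k/2}(1+|u_+|)^ke^{-2\pi|u_-|^2/t}$. Integrating first over the $u_j'$ contributes $t^{k/2}e^{-\sum r_j}$, which gives \eqref{eq:est}.

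The forms $\fg(x)$ and $\psi'(x)$ are integrable modulo the centralizer of $x$. Hence they are integrable against the right side of \eqref{eq:est}. By Fubini's theorem and \eqref{eq:heat}, the integrals
\[\int_D\fg(x)\wedge\varphi(u/\sqrt t),\qquad\int_P\psi'(x)\wedge\varphi((\uu,\vv)/\sqrt t)\]
are tempered distributions on $V$ and $V'$ which solve \eqref{eq:heat}. In the second we use a fixed orientation. By dominated convergence, their limits as $t\to0$ are the locally integrable functions $\int_{Z(u)}\fg(x)$ and $\int_{Z(\uu,\vv)}\psi'(x)$.

\emph{Step 2: passing from $V'$ to $V$.} Decompose both spaces under $\R[x]$. A pair of nonreal eigenvalues contributes the same quadratic space to both. A real eigenvalue contributes $\R^2$ to $V'$, and a hermitian line of sign $\pm$ to $V$. Since $w_t$ is invariant under rotations of these lines, we need only test against Schwartz functions $\beta=b(|u_1|^2,|u_2|^2,\dots)$ that are radial in them. Define $\beta'$ by substituting $\pm\uu_i\vv_i$ for $|u_i|^2$ and multiplying by the factors $(\uu_i\pm\vv_i)e^{-\pi(\uu_i\mp\vv_i)^2}$.

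Up to a constant, $\beta$ and $\beta'\prod\operatorname{sgn}\uu_i$ have the same pushforward to the space of invariants. The sign $\prod\operatorname{sgn}\uu_i$ is the one comparing our two orientations of $P$. The two Laplacians have the same radial part on the regular set, so $\Box\beta$ and $\Box\beta'$ are related in the same way. Thus the conclusions of Step 1 hold for $W'$ on $V$. In particular $w_t$ is a tempered solution of \eqref{eq:heat}.

\emph{Step 3: the initial value.} If $(u,u)<0$, both zero loci are empty. If $(u,u)>0$, they are the cone and the ball of rank $n-1$. Write $x$ in blocks relative to $u$, with corner $x^\flat$ and off-diagonal part $u^\flat$, or $(\uu^\flat,\vv^\flat)$ on the linear side. On the zero locus, the section of $x$ is the direct sum of the sections of these blocks. So the two limits in Step 1 are $B_{n-1}(x^\flat,u^\flat)$ and, by Stokes' theorem, $A_{n-1}(x^\flat,\uu^\flat,\vv^\flat)$. These elements match, they are regular for almost all $u$, and $u^\perp$ is not positive definite. By induction, $w_t\to0$ as $t\to0$.

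\emph{Step 4: uniqueness.} The Fourier transform satisfies $\partial_t\widehat w_t=c_0q\,\widehat w_t$ for a constant $c_0$. So the distribution $e^{-c_0tq}\widehat w_t$ is independent of $t$. It tends to zero, so $w_t=0$. Both $W$ and $W'$ are continuous on the regular set, so they agree there.
\end{proof}

\subsection{The identity on the group}
Let $V$ have signature $(n-1,1)$, put $H=\U(V)$, and write $y=y_v$. The diagonal of $D\times D$ is the zero locus of the tautological section of $\Hom(L_1,V/L_2)$. Let $\fg_0$ be its Green current multiplied by an invariant cutoff near the diagonal. Let $\fe_0=dd^c\fg_0+\delta_\Delta$.

For an $H$-invariant current $k$ on $D\times D$, let $k_g$ be its pullback by $z\mapsto(z,gz)$. Put
\[[k](g,u)=e^{-2\pi y(u,u)}\int_Dk_g\wedge\varphi(\sqrt y\,u),\qquad\cG(g,u)=e^{-2\pi y(u,u)}\xi(\sqrt y\,u)(z_g)+[\fg_0](g,u).\]
Comparisons like the next lemma also appear in \cite{Qiu}.

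\begin{lemma}[Changing the Green current]\label{lem:green}
Let $H$ act properly on a complex manifold, preserving a closed submanifold $Z$. Let $\fg,\fg'$ be invariant Green currents for $Z$ with conormal wave front sets. Then $\fg-\fg'=\beta+\partial a+\bar\partial b$ with $\beta,a,b$ invariant and $\beta$ smooth. The currents $a,b$ have conormal wave front sets, and are supported in any prescribed invariant neighborhood of $Z$.
\end{lemma}
\begin{proof}
Let $k$ be $\fg-\fg'$ times an invariant cutoff near $Z$, so that $dd^ck$ is smooth. Put $d_1(a,b)=\partial a+\bar\partial b$ and $d_2=dd^c$. Their symbols form an exact sequence. So for an invariant metric, $\mathsf L=(d_1d_1^*)^2+d_2^*d_2$ is elliptic. Averaging with a cutoff function for the proper action gives an invariant parametrix supported as near the diagonal as we like. Apply it to $k$ to get $k'$. Then $k-\mathsf Lk'$ is smooth, so $d_2d_2^*d_2k'$ is smooth. Hence $\mathsf L(d_2^*d_2k')$ is smooth, and so is $d_2^*d_2k'$. Take $(a,b)=d_1^*d_1d_1^*k'$.
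\end{proof}

From now on we allow archimedean test functions $f_v'=f'_{v,0}+sf'_{v,1}$. The formulas of \S\ref{sec:global} extend to them by linearity.

\begin{proposition}[Gaussian test function]\label{prop:gauss}
There are such an $f_v'$ and a function $\Psi_v\in\cS(H\times V)$ with the following properties. The function $f'_{v,0}$ matches the standard test function on the positive definite space. On regular orbits of signature $(n-1,1)$,
\begin{equation}\label{eq:arch}
-\partial\Orb(\yy,f_v')=\cG(g,u)+\Orb((g,u),\Psi_v).
\end{equation}
On regular orbits of signature $(n-k,k)$ with $k\ge2$, the derivative vanishes.
\end{proposition}
\begin{proof}
The polynomials $\alpha(g)$ with $\fg_{0,g}\ne0$ lie in a compact set, which contains all compact polynomials. Choose smooth compactly supported functions $b_j(\alpha)$ with sum $1$ near this set, and $\zeta_j\in\U(1)$ with $1+\zeta_jg$ invertible on the support of $b_j$. The Cayley transform $c_j(g)=i(1-\zeta_jg)(1+\zeta_jg)^{-1}$ takes unitary elements to self-adjoint ones, takes $S_n$ to real matrices, and preserves matching.

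Evaluate $\varphi(c_j(\gamma),\sqrt y\,\uu,\sqrt y\,\vv)e^{-2\pi y\vv\uu}$ at the base point of $P$ against a fixed volume element. Multiply by $b_j(\alpha)$ and by the ratio of the orientation sign to $\epsilon(\yy)$, which is a smooth function of $\alpha$. Let $\Phi'$ be the sum over $j$. It is Schwartz, since $\tr c_j(\gamma)^2$ is bounded on the support of $b_j$. Its weighted orbital integral is
\[e^{-2\pi y\vv\uu}\sum_jb_j(\alpha)\int_P\varphi(c_j(\gamma),\sqrt y\,\uu,\sqrt y\,\vv)(\det h)^{-s}.\]
Choose $f'_{v,0}$ with reduction $\Phi'$ at $s=0$. Choose $f'_{v,1}$ to cancel the derivative of that reduction in $s$. Theorem \ref{thm:lie} and \eqref{eq:B} now give all the assertions, with $\sum b_j\fg(c_j(g))$ in place of $\fg_{0,g}$ and with $\Psi_v=0$.

To replace one by the other, apply Lemma \ref{lem:green} on $\{g\in\GL(V):\det(1+\zeta_jg)\neq0\}\times D$. The sections of $\Hom(L,V/L)$ defined by $c_j(g)$ and by $g^{-1}$ both cut out $Z=\{gz=z\}$ transversally. For $g\in H$, the current $\fg_{0,g}$ is a cutoff of the Green current of the second.

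When $\alpha(g)$ is squarefree, $\{g\}\times D$ is transversal to $Z$, so the identity of the lemma restricts to it. The terms $\partial a+\bar\partial b$ integrate to zero against the closed form $\varphi(\sqrt y\,u)$, which decays rapidly on their support. The smooth term, multiplied by $b_j$, is Schwartz in $g$ at the base point of $D$: outside a compact set it equals $b_j\fg(c_j(g))$. Its wedge product with $\varphi(\sqrt y\,u)e^{-2\pi y(u,u)}$, summed over $j$, defines $\Psi_v$.
\end{proof}

\subsection{Action of the center of the enveloping algebra}
Let $\mathcal Z$ be the center of the enveloping algebra of $\mathfrak{gl}_n(\C)$. It acts on $f_2$, hence on the variable $g$ of $f_\natural$, and through base change on $f'_2$. Let $\Lambda$ be the adjoint of the Lefschetz operator of $D\times D$. On invariant currents the Casimir operators of the two factors agree. By Kuga's lemma and the K\"ahler identities, we may therefore scale the Casimir element $\mathsf C\in\mathcal Z$ so that on such currents
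\begin{equation}\label{eq:kahler}
\mathsf Ck\equiv\Lambda dd^ck\pmod{\operatorname{im}\partial+\operatorname{im}\bar\partial},\qquad\mathsf Ck=dd^c\Lambda k\quad\text{if }dk=0.
\end{equation}
The primitives in the first formula are differential operators applied to $k$.

Let $\varrho=(\frac{n-1}2,\dots,\frac{1-n}2)$. Let $\fa\subset\mathcal Z$ be the ideal of the set of infinitesimal characters obtained from $\varrho$ by changing two entries and keeping their sum.

\begin{lemma}[Differentiating the archimedean identity]\label{lem:casimir}\leavevmode
\begin{itemize}
\item[(a)] The ideal $\fa$ kills all currents on $D$. The only infinitesimal character killed by $\fa$ and $\mathsf C$ is $\varrho$.
\item[(b)] For $\mathsf z\in\fa\cup\{\mathsf C\}$, the orbital integrals of $\mathsf zf'_v$ vanish at $s=0$. Their derivatives vanish in signature $(n-k,k)$ for $k\ge2$. In signature $(n-1,1)$,
\[-\partial\Orb(\mathsf zf'_v)-\Orb(\mathsf z\Psi_v)=\begin{cases}0&\text{if }\mathsf z\in\fa,\\ [\Lambda\fe_0]&\text{if }\mathsf z=\mathsf C.\end{cases}\]
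\end{itemize}
\end{lemma}
\begin{proof}
(a) On the exterior algebra of the tangent space of $D$, the center of $H$ acts trivially and $\U(n-2)$ acts with highest weights $(1^a,0,\dots,0,(-1)^b)$. The principal series induced from such a weight has infinitesimal character obtained from $\varrho$ by changing entries $a+1$ and $n-b$, with the same sum. By the subquotient theorem, $\fa$ kills every irreducible representation that shares a compact type with this exterior algebra. So it kills the square integrable forms, and it is zero as a differential operator. Finally, two numbers are determined by their sum and the sum of their squares.

(b) By (F2), $\mathcal Z$ preserves matching. This gives the first assertion, since $\mathsf z$ kills the trivial representation. Applied to functions supported in the regular set, it also shows that the two radial parts of $\mathsf z$ agree at $s=0$. Where $\Orb(f'_v,0)$ vanishes identically, only this radial part contributes to $\partial\Orb(\mathsf zf'_v)$. It remains to compute $\mathsf z\cG$.

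Take $y=1$ to simplify notation. Commutativity of the star product gives
\[e^{2\pi(u,u)}\cG(g,u)=\int_D\xi(u)\,\fe_{0,g}+\int_{Z(u)}\fg_{0,g}.\]
The last integrand is smooth and compactly supported, since $(g,u)$ is regular. By (a), $\fa$ kills both terms. By \eqref{eq:kahler}, $\mathsf C$ takes the sum to
\[\int_D\xi(u)\,dd^c(\Lambda\fe_0)_g+\int_{Z(u)}(\Lambda\fe_0)_g=\int_D(\Lambda\fe_0)_g\wedge\varphi(u).\qedhere\]
\end{proof}

\section{The geometric side}\label{sec:geo}
\subsection{Shimura varieties and Hecke correspondences}\label{sec:sh}
Let $K\subset G(\A_f)$ be a neat level fixing the test function, and let $X=X_K$. This is a smooth projective variety over $E$. For each real place $v$, let $V^{(v)}$ be the nearby space, of signature $(n-1,1)$ at $v$. Then
\[X_v(\C)=\U(V^{(v)})(F)\backslash D\times G(\A_f)/K.\]
We enlarge $S$, by primes avoiding any given finite set, so that three conditions hold.
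\begin{itemize}
\item The level and the test function are standard outside $S$.
\item Over a finite extension $E'$ of $E$, the variety $X$ has the smooth projective model over $O_{E'}[1/S]$ of \cite{RSZ} and \cite[\S2]{MZ}.
\item The finite group through which the center of $G(\A_f)$ acts on $X$ has representatives supported at $S$.
\end{itemize}
We take $E'$ large enough to define the geometric components, and divide arithmetic degrees by $[E':E]$.

Let $T(f_i)=\sum_{KaK}f_i(a)T_{KaK}$. It extends to the model, since each $T_{KaK}$ is finite \'etale. For an invariant current $k$ on $D\times D$, let $k(f_i)$ be its Poincar\'e series on $X_v\times X_v$, weighted by $f_i$. Then $\fg_0(f_i)$ is a Green current for $T(f_i)$ with curvature $\fe_0(f_i)$.

Since $f$ is cuspidal, $T(f_i)$ kills the cohomology outside degree $d$ (\S\ref{sec:bc}). So the harmonic part $\fe_i$ of $\fe_0(f_i)$ satisfies $\Lambda\fe_i=0$, and $\fg_0(f_i)$ has no harmonic part. Let $\mathsf G$ be the Green operator of $\mathsf C$, and set
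\begin{equation}\label{eq:adm}
\beta_i=-\Lambda\mathsf G\,\fe_0(f_i),\qquad\fg_i=\fg_0(f_i)+\beta_i,\qquad\text{so that}\quad\mathsf C\beta_i=-\Lambda\fe_0(f_i).
\end{equation}
By \eqref{eq:kahler}, $\fg_i$ has harmonic curvature $\fe_i$ and no harmonic part. We call $\widehat T(f_i)=(T(f_i),\fg_i)$ the \emph{admissible} extension.

\subsection{The Poincar\'e bundle and special divisors}
For $\phi\in\cS(\VV_f)$ let $Z(\tau,\phi)=\sum_mZ(m,\phi)e^{2\pi i\operatorname{Tr}m\tau}$ be Kudla's series of special divisors. It is a Hilbert modular form of weight $n$ with values in $\Pic(X)_\C$ \cite{Liu11}. Its class on $X_v$ is represented by the Kudla--Millson theta form $\theta_{\mathrm{KM},v}(\tau,\phi)$.

Under the Weyl transform, the Kudla--Millson form is the wedge product of a holomorphic and an antiholomorphic Schwartz $1$-form \cite{KM,BMM}. Their theta series are harmonic $1$-forms on $X_v$, and we normalize them so that
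\begin{equation}\label{eq:KM}
\theta_v(\phi_1)\wedge\theta_v^\vee(\phi_2)=\theta_{\mathrm{KM},v}(\tau_0,\phi),\qquad\phi=(\phi_1\otimes\phi_2)^\ddagger.
\end{equation}
Normalize the Albanese map to kill the Hodge zero-cycle on each component. Pulling back the Poincar\'e bundle $\cP$ embeds $\mathrm{Cor}=\Hom_E(\Alb X,\Pic^0X)_\Q$ equivariantly in $\Pic(X\times X)_\Q$. The next statement is a version of Liu's doubling formula \cite[Theorem 1.7]{Liu}, with control of the coefficients.

\begin{proposition}[Doubling]\label{prop:double}
There is a $G(\A_f)^2$-equivariant map $(\phi_1,\phi_2)\mapsto Q\in\mathrm{Cor}_\C$ with the following properties.
\begin{itemize}
\item[(a)] If $\phi_1,\phi_2$ are algebraic, then $Q\in\Omega\cdot\mathrm{Cor}_{\Qb}$.
\item[(b)] At every $v$, the class of $Q$ is the average of $\theta_v(\phi_1)\boxtimes\theta_v^\vee(\phi_2)$ over the diagonal center.
\item[(c)] $\Delta^*Q=Z(\tau_0,\phi^{\mathrm{av}})$ in $\Pic(X)_\C$, where $\phi^{\mathrm{av}}$ is the average of $\phi$ over the center.
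\end{itemize}
\end{proposition}
\begin{proof}
For $n\ge3$, the space $H^1$ of the tower is a multiplicity-free sum of irreducible Weil representations $\omega(\mu',\varepsilon',\chi')$, with $\mu'$ of weight one \cite[\S4]{Liu}. Let $\omega_\chi$ be a central quotient of $\omega$ occurring in it. The polarization given by the Hodge bundle has a nonzero component in $\omega_\chi\boxtimes\omega_\chi^\vee$. So this irreducible representation lies in $\mathrm{Cor}_\C$, and we get an equivariant map $Q_\chi$ defined over $\Qb$.

By multiplicity one, the $\chi$-part of $\theta_v\boxtimes\theta_v^\vee$ is $c_{\chi,v}$ times the class of $Q_\chi$. Restrict to the diagonal. The class of $\Delta^*Q_\chi$ is not identically zero, since the product of a holomorphic $1$-form and its conjugate is not exact. By \eqref{eq:KM}, $c_{\chi,v}\Delta^*Q_\chi$ is homologous to a value of $Z(\tau_0,\cdot)$, which is independent of $v$ and lies in $\Omega\cdot\Pic(X)_{\Qb}$. Hence $c_{\chi,v}=c_\chi\in\Omega\Qb$. The sum $Q=\sum c_\chi Q_\chi$ satisfies (a) and (b).

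The difference of the two sides of (c) is an equivariant map $\cS(\VV_f)\to\varinjlim\Pic^0(X)_\C$, invariant under the center. If it is nonzero, then some $\omega(\mu',\varepsilon',1)$ is a quotient of $\cS(\VV_f)$. At almost all split places, the unramified theta correspondence for $(\GL_n,\GL_2)$ forces $q_w^{(n-3)/2}$ to be one of its Satake parameters. But with $\nu=\mu'(\varpi)$, these parameters are $\nu q_w^{(n-2)/2-j}$ for $0\le j\le n-2$, and $\nu^{1-n}$ \cite[Appendix D]{Liu}. Comparing absolute values gives $n=3$ and $\nu^2=1$. Then $\mu'^2=1$, which is impossible in weight one.
\end{proof}

\subsection{Definition of the height}
Let $\widehat Q$ be the extension of $Q$ given by the canonical model and metric of $\cP$. Its curvature $c_1(\widehat Q)$ is the harmonic form in (b).

\begin{definition}[$h(f)$]\label{def:h}
For an algebraic cuspidal test function, put
\[h(f)=\vol(K)^2\,\widehat{\deg}\bigl(\widehat T(f_1)\cdot\widehat T(f_2)\cdot\widehat Q\bigr)\in\C/\Omega\cL_S.\]
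\end{definition}

The class $Q$ is a combination of bundles $(a\times b)^*\cP$, where $a\colon X\to A$ and $b\colon X\to A^\vee$ factor through the Albanese map. By \cite[Theorem 1.1]{Liu} one can take $A=A_\mu$. The corresponding Fourier--Jacobi cycle on $X\times X\times A$ is
\[\FJ(f_1,f_2;a)=(T(f_1)\times T(f_2)\times1)_*(1,1,a)_*[X].\]

\begin{lemma}[$h(f)$ is a height]\label{lem:height}
Suppose $T(f_i)=T(f_i^-)^{t}\circ T(f_i^+)$, where both factors kill the cohomology outside degree $d$. Modulo $\cL_S$, the Beilinson--Bloch--Poincar\'e height of $\FJ(f_1^+,f_2^+;a)$ and $\FJ(f_1^-,f_2^-;b)$ is $\widehat T(f_1)\cdot\widehat T(f_2)\cdot(a\times b)^*\widehat\cP$.
\end{lemma}

Every cuspidal $f$ has such a factorization, with a Bernstein idempotent as one factor.

\begin{proof}
By definition, the height is the Beilinson--Bloch pairing on $X\times X\times A^\vee$ of the second cycle with $(T(f_1^+)\times T(f_2^+))_*(\Delta\cdot(a\times1)^*\cP)$. Extend this class using the admissible correspondences, $\widehat\cP$, and any Green current $\fg_\Delta$. The harmonic kernels act only on forms of degree $2d$ along $X\times X$. The curvature of $\widehat\Delta\cdot\widehat\cP$ has degree $2d+1$ there. So this extension has zero curvature, and it computes the height away from $S$.

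Move $\widehat T(f_i^-)$ to the other side. A composite of admissible correspondences is admissible, since Hecke operators commute with harmonic projection. We obtain the stated triple product, plus a term in which the harmonic kernels act on $\fg_\Delta\wedge c_1(\widehat\cP)$. That current has degree $2d-1$ along $X\times X$, so the term vanishes.
\end{proof}

By the choice at $w$, the two correspondences meet properly on the generic fiber. Therefore
\begin{equation}\label{eq:split}
h(f)=\NT(f)+\sum_{v\mid\infty}R_v(f),\qquad R_v(f)=\vol(K)^2\int_{X_v\times X_v}(\fg_1*\fg_2)\wedge c_1(\widehat Q).
\end{equation}
Here $\NT(f)$ is $\vol(K)^2$ times the degree of $\widehat Q$ on the derived $1$-cycle $T(f_1)\cdot T(f_2)$.

The currents $\fg_i$ are invariant under the diagonal center, so we may ignore the averaging in (b). Unfolding and \eqref{eq:KM} then give, for $k=\fg_0$ and for $k=\Lambda\fe_0$,
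\begin{equation}\label{eq:unfold}
\vol(K)^2\int_{T(f_1)}k(f_2)\wedge c_1(\widehat Q)=\sum_{(g,u)}[k](g,u)\prod_{v'\ne v}\Orb((g,u),f_{v'}).
\end{equation}
The sum is over the regular rational orbits for $V^{(v)}$.

\section{Intersection numbers with special divisors}\label{sec:int}
Only finitely many rational $\alpha$ meet the support of $f$ at the finite places and are compact at all real places. Choose $f''_v$ for them by Lemma \ref{lem:swap}(b). Let $f'_{\mathrm{fin}}$ be the finite part of $f'$. Let $\SL_2(F_\infty)$ act on the $V'$-variable of $f''_{\natural,s}$ by the Weil representation.

Translating from $\tau_0$ to $\tau$ in weight $n$, the right side of \eqref{eq:rtf} for $f'_{\mathrm{fin}}\otimes f''_\infty$ becomes a function $\Theta(\tau,s)$. The partial Gaussian has weight one. So Poisson summation on $V'$ shows that $\Theta(\tau,s)$ transforms with weight $n$ under a congruence subgroup, as in \cite{Z}. By construction
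\begin{equation}\label{eq:theta}
\partial\Theta(\tau_0)=\partial I(f'_{\mathrm{fin}}\otimes f''_\infty).
\end{equation}
Since $\VV$ is incoherent, every rational orbit has a place where its hermitian space differs from $\VV$. Its local orbital integral vanishes there. So only orbits with exactly one such place contribute to the derivative, and only that factor is differentiated.

The next argument follows \cite{Z,MZ}, with Lemma \ref{lem:aux} supplying cycles of degree zero.

\begin{proposition}[Height of the fixed-point cycle]\label{prop:NT}
We have $\NT(f)\equiv-\partial\Theta(\tau_0)$ modulo $\Omega\cL_S$.
\end{proposition}
\begin{proof}
Parametrize $T(f_1)$ by Shimura varieties of deeper level. This writes $f_\natural$ as a finite sum of tensors $\psi\otimes\phi$. It writes $\NT(f)$ as the corresponding sum of volume-normalized degrees of $\Delta^*\widehat Q$ on the derived cycles $C=\Delta^*T(\psi)$. We treat one summand and leave the sum implicit.

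The cycle $C$ is invariant under the center, so we may replace $\phi$ by $\phi^{\mathrm{av}}$. By Lemma \ref{lem:aux}, $C$ is the difference of a cycle and its translate by an element of $\SL_n(F_w)$. Such elements fix the geometric components. Hence $C$ has degree zero on every component. The same lemma shows that the generic fiber of $C$ misses all special divisors $Z(m,\phi)$, and that no term with $m=0$ occurs.

Give $Z(m,\phi)$ its Kudla--Rapoport extension and Kudla's Green function. Let $\Int^S(m,\tau)$ be the sum of its local intersection numbers with $C$ at all places outside $S$, including the archimedean ones, times $e^{2\pi i\operatorname{Tr}m\tau}$. For regularly supported functions, these local numbers are computed by uniformization in \cite{Z,MZ} and \cite[Theorem 1.8]{Liu}:
\begin{itemize}
\item At a split place the intersection is empty.
\item At an inert place $v$ it is the sum, over orbits for the nearby space, of $2\Int(g,u)\log q_v$ times the orbital integral away from $v$.
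\item At a real place it is the same sum, with $\xi(\sqrt{\operatorname{Im}\tau_v}\,u)(z_g)$ as the local factor.
\end{itemize}
Apply (F4) at the inert places, and the case $n=1$ of Theorem \ref{thm:lie} at the real places. We find that $\Int^S(m,\tau)$ is the part of the $m$-th term of $-\partial\Theta(\tau)$ in which a place outside $S$ is differentiated. The remaining part is a finite sum of totally definite terms. It lies in $\cL_S\,e^{2\pi i\operatorname{Tr}m\tau}$, because $f'_{\mathrm{fin}}$ is algebraic.

Write $Z(\tau,\phi)=\sum_jF_j(\tau)D_j$. Here the $F_j$ have algebraic coefficients $a_j(m)$, and the $D_j$ are divisors missing the generic fiber of $C$. Extend them to arithmetic divisors $\widehat D_j$. Let $r(\tau)$ be the smooth function of mean zero on each component with
\[dd^cr(\tau)=\theta_{\mathrm{KM}}(\tau,\phi)-\sum_jF_j(\tau)c_1(\widehat D_j).\]
Let $\mathcal H(\tau)$ be the intersection, away from $S$, of $C$ with $\sum F_j(\tau)\widehat D_j+(0,r(\tau))$. It transforms with weight $n$.

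The $m$-th coefficient of this arithmetic divisor has the same generic class and curvature as the extension of $Z(m,\phi)$. So they differ by a principal arithmetic divisor which does not depend on $\tau$, by components of fibers, and by locally constant functions. The last two kinds pair to zero with $C$, since the model is smooth and $C$ has degree zero. By the product formula, the first contributes an element of $\cL_S$. Altogether
\[\mathcal H(\tau)+\partial\Theta(\tau)=\sum_m\ell_m\,e^{2\pi i\operatorname{Tr}m\tau},\qquad\ell_m\in\cL_S.\]
This is a holomorphic Hilbert modular form of weight $n$. Expand its coefficients in a $\Qb$-basis of $\cL_S$. Each coordinate is a modular form with algebraic coefficients, so the value at $\tau_0$ lies in $\Omega\cL_S$.

At $\tau_0$, our arithmetic divisor has the same class and curvature as $\Delta^*\widehat Q$, by Proposition \ref{prop:double}. Both have coefficients in $\Omega\Qb$. The same degree zero argument gives $\mathcal H(\tau_0)\equiv\NT(f)$.
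\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Let $f$ and $f'_{\mathrm{fin}}$ be as in \S\ref{sec:global}, and take $f'_v$ from Proposition \ref{prop:gauss} at the real places. Let $\TT$ be the spherical Hecke algebra of $G\times G$ at the split places outside $S$. It acts compatibly on $f$ and $f'$. For $t\in\TT$, form $\Theta$ from $tf'$ and define the complex number
\[N(t)=-\partial\Theta(\tau_0)+\sum_{v\mid\infty}R_v(tf).\]
If $t$ is algebraic and we add its primes to $S$, then \eqref{eq:split} and Proposition \ref{prop:NT} give
\begin{equation}\label{eq:hN}
h(tf)\equiv N(t)\pmod{\Omega\cL_S}.
\end{equation}
All identities below are exact.

\subsection{Spectral expansion}
For a real place $v$, let $\mathcal J_v(t,\Psi_v)$ be the relative trace formula
\[\iint K_{f_1}(x,x')K_{f_2}(x,x')\theta(x,\phi_1)\theta^\vee(x',\phi_2)\,dx\,dx'\]
on the compact quotient of $\U(V^{(v)})$. Here the test function is $tf$ away from $v$, and has reduction $\Psi_v$ at $v$. Its geometric side is the sum of the regular orbital integrals.

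Subtract the geometric expansion of \eqref{eq:theta} from that of $\partial I(tf')$. The terms differentiated at finite places cancel. So do the terms $\xi(\sqrt y\,u)(z_g)$ in \eqref{eq:arch}. By \eqref{eq:unfold}, what remains is
\[-\partial I(tf')=-\partial\Theta(\tau_0)+\sum_{v\mid\infty}\Bigl(\vol(K)^2\int_{T(f_1)}\fg_0(f_2)\wedge c_1(\widehat Q)+\mathcal J_v(t,\Psi_v)\Bigr),\]
where $f_i$ now denotes the components of $tf$. Since $\fg_1*\fg_2=\delta_{T(f_1)}\wedge\fg_2+\fg_1\wedge\fe_2$, we obtain from \eqref{eq:adm} that
\begin{equation}\label{eq:N}
N(t)=-\partial I(tf')+\sum_{v\mid\infty}\bigl(-\mathcal J_v(t,\Psi_v)+r_v(t)+r_v'(t)\bigr),
\end{equation}
where
\[r_v(t)=\vol(K)^2\int_{T(f_1)}\beta_2\wedge c_1(\widehat Q),\qquad r_v'(t)=\vol(K)^2\int\fg_1\wedge\fe_2\wedge c_1(\widehat Q).\]
The three terms indexed by $v$ expand over automorphic representations $\sigma_1\boxtimes\sigma_2$ of $\U(V^{(v)})^2$. The expansions converge absolutely: the quotient is compact, and in $r_v$ and $r'_v$ a current is paired with a smooth form. Each summand is a sum of products of two Fourier--Jacobi periods. Together with \eqref{eq:rtf}, this gives
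\begin{equation}\label{eq:spec}
N(t)=\sum_\fm N_\fm\,\fm(t),\qquad\sum_\fm|N_\fm|<\infty.
\end{equation}
Here $\fm=(\fm_1,\fm_2)$ runs over the characters of $\TT$ attached to pairs of conjugate self-dual cuspidal representations. They are characters of unitary representations, so by Stone--Weierstrass the coefficients of any such expansion are unique. By \S\ref{sec:bc}, each $\fm_i$ has a well-defined infinitesimal character at each real place.

\subsection{Cancellation of the non-cohomological terms}
\begin{proposition}[Only cohomological terms survive]\label{prop:cancel}
If $N_\fm\neq0$, then $\fm_1$ and $\fm_2$ have infinitesimal character $\varrho$ at every real place.
\end{proposition}
\begin{proof}
Fix a real place $v$ and $\mathsf z\in\fa\cup\{\mathsf C\}$. Multiply the $\fm$-term of \eqref{eq:spec} by the eigenvalue $\mathsf z(\fm_2)$ at $v$. We follow the effect on each term of \eqref{eq:N}.

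The terms indexed by $v'\ne v$ disappear, because there $\sigma_{2,v}$ is trivial. The term $r_v'$ disappears, because $\fe_2$ is harmonic. The first two terms become $-\partial I(\mathsf z\,tf')-\mathcal J_v(t,\mathsf z\Psi_v)$. The orbital integrals of $\mathsf zf'_v$ vanish, so only the factor at $v$ is differentiated. By Lemma \ref{lem:casimir}(b) and \eqref{eq:unfold}, this expression is zero for $\mathsf z\in\fa$. For $\mathsf z=\mathsf C$ it is
\[\vol(K)^2\int_{T(f_1)}\Lambda\fe_0(f_2)\wedge c_1(\widehat Q).\]
The term $r_v$ becomes zero for $\mathsf z\in\fa$, by Lemma \ref{lem:casimir}(a). For $\mathsf z=\mathsf C$ it becomes the negative of the last display, by \eqref{eq:adm}.

In both cases $\sum_\fm\mathsf z(\fm_2)N_\fm\fm(t)=0$ for all $t$. Hence $\mathsf z(\fm_2)N_\fm=0$, and Lemma \ref{lem:casimir}(a) gives the claim for $\fm_2$.

This argument used only matching, cuspidality, the condition at $w''$, and regular support at one place. By Lemma \ref{lem:swap}(a) and the choice at $w'$, it also applies to $(\iota f,\iota f'_{\mathrm{fin}})$. The exchange does not alter $R_v$, since the star product is commutative. It does not alter $\partial\Theta(\tau_0)$, by \eqref{eq:theta}, Lemma \ref{lem:swap}(b), and the symmetry of $I$. So it merely exchanges $\fm_1$ and $\fm_2$ in \eqref{eq:spec}. This gives the claim for $\fm_1$.
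\end{proof}

\subsection{Conclusion}
Only finitely many automorphic representations of the given level have infinitesimal character $\varrho$. By Proposition \ref{prop:cancel}, the sum \eqref{eq:spec} is therefore finite. Its characters are algebraic, by \S\ref{sec:bc}.

Let $\fm_\Pi$ be the character of $\Pi=\Pi_1\boxtimes\Pi_2$. By \cite{Ram} there is an algebraic $t\in\TT$, supported away from any prescribed finite set, on which $\fm_\Pi$ is $1$ and the other characters vanish. Then $N(t)=N_{\fm_\Pi}$. By (F3), the terms $\mathcal J_v$, $r_v$ and $r'_v$ contribute nothing to this coefficient. So \eqref{eq:hN} becomes
\[h(tf)\equiv-\partial I_\Pi(tf')\pmod{\Omega\cL_S}.\]
The $L$-function in \eqref{eq:factor} vanishes at $s=0$, so only that factor is differentiated. By (F2), the local factors at $s=0$ are $J_{\pi_v}(f_v)/\kappa(\pi_v)$, at the real places as well.

Let $S_1$ consist of the primes below $w,w',w''$, those added in \S\ref{sec:sh}, and those supporting $t$. The component of $tf$ at $S_1$ has nonzero relative character, by \S\ref{sec:global}. This proves Theorem \ref{thm:main}.\qed

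\end{document}
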